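\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{rem}[theorem]{Remark}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\cH}{\mathcal{H}}

\title{Twisted Floer homology and the classification of exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that equality of countable sets of real numbers is Borel reducible to diffeomorphism of small exotic $\R^4$'s. In particular, no countable Borel equivalence relation classifies the smooth structures on $\R^4$. The same holds for the interior of any compact smooth $4$--manifold with nonempty boundary. The proof uses Floer homology with twisted coefficients in Novikov fields of all positive characteristics.
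\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

The existence of exotic smooth structures on $\R^4$ follows from the work of Freedman \cite{Fr} and Donaldson \cite{Do}. Gompf \cite{Go85} found infinitely many and Taubes \cite{Ta87} found a continuum. DeMichelis and Freedman \cite{DF} found a continuum of \emph{small} ones, meaning that every compact subset embeds in the standard $\R^4$.

Once the number of smoothings is known, one can ask how hard they are to classify. An equivalence relation $E$ is \emph{Borel reducible} to another one $E'$ if there is a Borel map $f$ such that $x\,E\,y$ if and only if $f(x)\,E'\,f(y)$. Two benchmarks will concern us. The relation $E_0$ is eventual equality of binary sequences. The relation $=^+$ of Friedman and Stanley \cite{FrSt} is defined on $(2^\N)^\N$ by
\[
x=^+y\quad\Longleftrightarrow\quad \{x_i\,|\,i\in\N\}=\{y_i\,|\,i\in\N\}.
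\]
Every Borel equivalence relation with countable classes, such as $E_0$, reduces to $=^+$, but $=^+$ reduces to none of them; see \cite{Gao}.

Bergfalk and Smythe \cite[Question 6]{BS} ask for the Borel complexity of diffeomorphism among the smoothings of $\R^4$. They report the following result of Gompf and Panagiotopoulos, which is the best lower bound known to us.

\begin{thm*}
The relation $E_0$ is Borel reducible to diffeomorphism of smoothings of $\R^4$. There is a topological $4$--manifold for which $=^+$ is Borel reducible to diffeomorphism of its smoothings.
\end{thm*}

This leaves open whether the smoothings of $\R^4$ itself can be classified by a countable Borel equivalence relation. We show that they cannot. Our main theorem is the following.

\begin{theorem}
\label{theorem:main}
Let $X$ be the interior of a compact connected smooth $4$--manifold with nonempty boundary, for instance $X=\R^4$. There is a Borel map which assigns to each $x\in(2^\N)^\N$ a smooth manifold $X_x$ homeomorphic to $X$, such that
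\[
X_x \text{ is diffeomorphic to } X_y\quad\Longleftrightarrow\quad x=^+y.
\]
When $X=\R^4$, every $X_x$ is small.
\end{theorem}

\begin{corollary}
Diffeomorphism of small exotic $\R^4$'s is not Borel reducible to any countable Borel equivalence relation. In particular it is not reducible to $E_0$, nor to isomorphism of finitely generated groups.
\end{corollary}

Diffeomorphisms are not required to preserve orientation.

\begin{rem}
Theorem \ref{theorem:main} is a lower bound and does not answer \cite[Question 6]{BS} completely. We do not determine whether diffeomorphism of exotic $\R^4$'s is Borel complete, or whether it is a Borel relation.
\end{rem}

One of our tools is related to the computation of Ai and Peters \cite{AP}. Over a Novikov field the element $1-t^d$ is invertible for $d\neq0$, so a nonseparating sphere kills twisted Floer homology. They deduce, by changing the monodromy one Dehn twist at a time, that every torus bundle has twisted Floer homology of rank one. We use the $T^3$ case of the monopole version of this result \cite[Theorem 42.7.1]{KM}, because we need cobordism maps in odd characteristic. The rank one statement makes the twisted Floer homology of $Y\#T^3$ multiplicative in $Y$ under connected sum. The vanishing caused by spheres, in its $4$--dimensional form, singles out one member of a family of cobordisms $W(k)$, $k\in\Z$.

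On a subspace of codimension one, the map induced by $W(k)$ is $k$ times the map induced by $W(1)$. By stacking these cobordisms we obtain an exotic $\R^4$ whose end is Floer-theoretically trivial in exactly a prescribed set of characteristics. An infinite end sum of such manifolds remembers a countable family of sets of primes.

Several ingredients come from earlier work. Floer homology of an end was introduced by Gadgil \cite{Ga}. Eli, Hom and Lidman \cite{EHL} used its grading to distinguish countably many exotic $\R^4$'s and smoothings of $M\times\R$, the latter reproving a theorem of Bi\v{z}aca and Etnyre \cite{BE}. Our building block, and the way we embed it using two vanishing cycles, are modeled on Gompf's infinite order corks \cite{Go17}. The linear dependence on $k$ is a form of the Morgan--Mrowka--Szab\'o formula \cite{MMS}, used as in \cite{FPS}. The use of Legendrian Whitehead doubles follows the construction of Stein Casson handles \cite{Go98}.

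Section \ref{section:review} reviews twisted coefficients and treats the basic example $T^2\times D^2$. Section \ref{section:cobordisms} constructs the cobordisms $W(k)$ and computes their effect. Section \ref{section:ends} proves Theorem \ref{theorem:main}.

\section{Review of Twisted Coefficients}
\label{section:review}

Fix a prime $p$, and let
\[
\Lambda=\Big\{\sum_{r\in\R}a_rt^r\ \Big|\ a_r\in\mathbb{F}_p,\ \#\{r\le c\,|\,a_r\neq0\}<\infty\text{ for all }c\Big\}
\]
be the Novikov field of characteristic $p$. A $1$--cycle $\eta$ in a closed oriented $3$--manifold $Y$ determines a local system $\Gamma_\eta$ with fiber $\Lambda$ for monopole Floer homology. Suppose that some integral cohomology class evaluates to $1$ on $\eta$. Since $t-t^{-1}$ is invertible, the ``to'' and ``from'' versions of Floer homology then agree, and give a finite dimensional vector space $\HM(Y;\Gamma_\eta)$.

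A cobordism with a $2$--chain joining the given $1$--cycles induces a linear map. It is defined up to an overall sign by summing over Spin$^c$ structures, and these maps satisfy the composition law. See \cite{KM} and \cite[Section 2]{KM2}. We need the following facts from \cite[Section 2.6 and Theorem 3.2]{KM2}, where the second is deduced from the first.

\begin{theorem}
\label{theorem:KM}
\begin{enumerate}
\item If $\eta$ is a circle factor of $T^3$, then $\HM(T^3;\Gamma_\eta)\cong\Lambda$.
\item For $i=1,2$, let $T_i\subset Y_i$ be a torus meeting a curve $\eta_i$ transversely in one point. Cut along the $T_i$ and reglue crosswise, to obtain a manifold $\widetilde Y$ in which the $\eta_i$ join to form a curve $\widetilde\eta$. Then the excision cobordism induces an isomorphism
\[
\HM(Y_1;\Gamma_{\eta_1})\otimes_\Lambda\HM(Y_2;\Gamma_{\eta_2})\to\HM(\widetilde Y;\Gamma_{\widetilde\eta}).
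\]
\end{enumerate}
\end{theorem}

The excision cobordism is a product outside of a piece $T^2\times(\text{saddle})$.

\subsection{Connected sum with the three-torus}

Let $Y$ be a closed connected oriented $3$--manifold with a base ball. Form $Y^\sharp=Y\#T^3$ at this ball, let $\eta=\{\mathrm{pt}\}\times S^1\subset T^2\times S^1$, and put
\[
\cH(Y)=\cH_p(Y)=\HM(Y^\sharp;\Gamma_\eta).
\]
Let $W\co Y\to Y'$ be a connected cobordism with a framed \emph{base arc} joining the base balls. Summing $W$ with $T^3\times I$ along this arc and using the $2$--chain $\eta\times I$, we get a map $F_W\co\cH(Y)\to\cH(Y')$. It is defined up to sign and is functorial. Changing the framing of the arc composes $F_W$ with an automorphism, so the rank is unaffected.

Given two such cobordisms, $W_1\#W_2$ denotes their sum along the base arcs, with a parallel base arc.

\begin{proposition}
\label{proposition:kunneth}
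We have $\cH(S^3)\cong\Lambda$. There are isomorphisms $\cH(Y_1)\otimes\cH(Y_2)\cong\cH(Y_1\#Y_2)$ under which $F_{W_1\#W_2}$ corresponds to $F_{W_1}\otimes F_{W_2}$, up to signs.
\end{proposition}

\begin{proof}
The first claim is Theorem \ref{theorem:KM}(1). For the second, cut $Y_1^\sharp$ and $Y_2^\sharp$ along tori $T^2\times\{\mathrm{pt}\}$ away from the connected sum regions. Regluing gives $(Y_1\#Y_2)^\sharp$, so Theorem \ref{theorem:KM}(2) provides the isomorphism. The $W_i$ are inserted in the region where the excision cobordism is a product. Hence inserting them before or after the excision gives diffeomorphic cobordisms, and the composition law applies.
\end{proof}

The next lemma is not needed when $X=\R^4$.

\begin{lemma}
\label{lemma:nonzero}
For every $M$ we have $\dim\cH(M)=\dim\cH(-M)>0$.
\end{lemma}

\begin{proof}
The equality is the duality of Floer homology under reversal of orientation. The group $\cH(M)$ is the sutured monopole homology, with local coefficients, of the complement of a ball in $M$ with one suture. The integral version of this sutured homology is
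\[
G=\HM(M\#(S^1\times\Sigma_2)\,|\,\Sigma_2),
\]
where $\Sigma_2$ is a closed surface of genus two. By \cite[Section 4]{KM2}, the version over the Novikov ring with integer coefficients is the tensor product of $G$ with that ring. By the universal coefficient theorem it therefore suffices to show that $G\otimes\mathbb{Q}\neq0$.

By \cite{KLT}, this is equivalent to the nonvanishing of the corresponding summand of $HF^+$, and hence of $\widehat{HF}$. By the K\"unneth formula \cite{OS}, that summand is the tensor product of $\widehat{HF}(M;\mathbb{Q})$ with a nonzero group. Finally $HF^+(M;\mathbb{Q})\neq0$, and so $\widehat{HF}(M;\mathbb{Q})\neq0$, by \cite[Corollary 35.1.3]{KM} and \cite{KLT}.
\end{proof}

Let $V$ be a compact connected oriented $4$--manifold with connected boundary $Y$. Put $V^\sharp=V\natural(T^2\times D^2)$, so that $\partial V^\sharp=Y^\sharp$. The relative invariant of $V^\sharp$, taken with the $2$--chain $\{\mathrm{pt}\}\times D^2$, is an element
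\[
e(V)\in\cH(Y),
\]
defined up to sign. The composition law gives $F_W(e(V))=\pm e(V\cup W)$.

Now let $O$ be a compact connected $4$--manifold with boundary $-Y^\sharp$ and $b^+(O)\geq2$. Fix a Spin$^c$ structure $\mathfrak{s}$ on $O$, and suppose that $\eta$ bounds a real $2$--chain in $O$. The gluing theorem \cite[Theorem 3.5.3 and Section 27]{KM} gives a linear map $c\co\cH(Y)\to\Lambda$ such that, for every $V$ bounded by $Y$,
\begin{equation}
\label{eq:pairing}
c(e(V))=\pm\sum_{\mathfrak{u}|_O=\mathfrak{s}}SW(V^\sharp\cup O,\mathfrak{u})\,t^{\langle c_1(\mathfrak{u}),\nu\rangle}.
\end{equation}
Here $\nu$ is the $2$--cycle formed from the chain in $O$ and $\{\mathrm{pt}\}\times D^2$.

\begin{lemma}
\label{lemma:symplectic}
Suppose that $H_2(V;\Z)=0$, that $Z=V^\sharp\cup O$ is symplectic with $b^+(O)\geq2$, and that $T=T^2\times\{0\}$ is a symplectic torus. Then $\eta$ bounds a real $2$--chain in $O$. If $\mathfrak{s}$ is the restriction of the canonical Spin$^c$ structure, then $c(e(V))\neq0$.
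\end{lemma}

\begin{proof}
There is a class in $H_2(Z;\R)$ having intersection number $1$ with $T$. Its image in $H_2(V^\sharp,\partial V^\sharp;\R)\cong\R$ is the class of $\{\mathrm{pt}\}\times D^2$, so $\eta$ bounds in $O$.

Since $H^2(Z,O)\cong H_2(V^\sharp)=\Z[T]$, the Spin$^c$ structures in \eqref{eq:pairing} differ from the canonical one by multiples of $PD[T]$. As $\nu\cdot T=\pm1$, they contribute to different powers of $t$. The canonical one has coefficient $\pm1$ by Taubes's theorem \cite{Ta94}.
\end{proof}

Taking $V=B^4$ and $T$ an elliptic fiber of a K3 surface, we see that $e(B^4)$ generates $\cH(S^3)$.

\subsection{Example: regluing $T^2\times D^2$}

Let $C^\circ$ be a connected cobordism from $T^3=\partial(T^2\times D^2)$ to a connected manifold $S$. Let $\varphi\in SL_3(\Z)$ be conjugate to an elementary matrix, and put $C(k)=(T^2\times D^2)\cup_{\varphi^k}C^\circ$.

\begin{proposition}
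\label{proposition:linear}
There are $u,v\in\cH(S)$ with $e(C(k))=\pm(u+kv)$ for all $k\in\Z$.
\end{proposition}

\begin{proof}
Let $\psi\in\widehat{\HM}_\bullet(T^3;\Z)$ be the untwisted relative invariant of $T^2\times D^2$. By the composition law, $\pm e(C(k))$ is the image of $\varphi_*^k\psi$ under the map induced by $C^\circ\natural(T^2\times D^2)$. This cobordism does not depend on $k$, and its local system is trivial on the incoming end. So it suffices to show that $(\varphi_*-1)^2=0$.

The group $\widehat{\HM}_\bullet(T^3;\Z)$ is supported in the torsion Spin$^c$ structure, and each nonzero graded piece is $\Z^3$ \cite[Section 3.7]{KM}. Thus each piece gives a homomorphism $\rho\co SL_3(\Z)\to GL_3(\Z)$. By \cite{St}, $\rho$ is the product of a polynomial representation and a commuting representation with finite image.

If the polynomial factor is trivial, then so is $\rho$, because finite subgroups of $GL_3(\Z)$ are solvable and $SL_3(\Z)$ is perfect. Otherwise the polynomial factor is the standard representation or its dual. The finite factor is then scalar, hence trivial. In all cases $(\rho(\varphi)-1)^2=0$.
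\end{proof}

\section{Cobordisms which multiply by $k$}
\label{section:cobordisms}

\subsection{The building block}

Give $T^2=\R^2/\Z^2$ coordinates $(x_1,x_2)$, and let $a=\{x_2=0\}$ and $b=\{x_1=0\}$. Let $\Sigma$ be the complement of a small open disk centered at $(\frac12,\frac12)$. The arc $\alpha=\Sigma\cap\{x_2=\frac12\}$ misses $a$ and meets $b$ once. Let $S^1_s$ and $S^1_y$ be copies of $\R/\Z$ with coordinates $s$ and $y$.

For $k\in\Z$, form $N_k$ by gluing to $\Sigma\times S^1_s$ a solid torus $V_k$ with meridian $[S^1_s]+k[\partial\Sigma]$. Let $V_a$ and $V_b$ be tubular neighborhoods of small radius $r$ of $a\times\{\frac13\}$ and $b\times\{\frac23\}$. Put
\[
E_k=\big(N_k-\operatorname{int}(V_a\cup V_b)\big)\times S^1_y.
\]
Its boundary is a pair of $3$--tori and does not depend on $k$. It contains four disjoint curves:
\begin{itemize}
\item $a'=a\times\{\frac13-r\}\times\{\frac34\}$ and $b'=b\times\{\frac23+r\}\times\{\frac14\}$;
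\item the meridian $\ell$ of $V_b$ with $x_2=\frac12$ and $y=0$;
\item $m=\{q\}\times S^1_y$, where $q\in\partial V_a$ lies over $q_0=(\frac14,\frac r2)\in\Sigma$ and has $s<\frac13$.
\end{itemize}
We frame the first three by pushing in the $y$--direction, and give $m$ the product framing.

\begin{lemma}
\label{lemma:convex}
The manifold $E_1$ has a symplectic form $\omega$ with weakly convex boundary, such that $a'\cup b'\cup\ell\cup m$ is isotopic to a Legendrian link with contact framings $0,0,0,-1$ respectively. Moreover, $\omega$ has nonzero integral over $\partial V_b\times\{0\}$.
\end{lemma}

\begin{proof}
Give $T^2\times S^1_s\times S^1_y$ the symplectic form
\[
\omega_0=(dx_1+dx_2)\wedge dy+(dx_1-dx_2)\wedge ds.
\]
The tori $\{\mathrm{pt}\}\times S^1_s\times S^1_y$ are Lagrangian. So $N_1\times S^1_y$ is obtained by Luttinger surgery \cite{ADK}, and $\omega_0$ extends from $\Sigma\times S^1_s\times S^1_y$ to a symplectic form on it.

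With $\xi=x_1+x_2$ we have
\[
\omega_0=d\xi\wedge d(y+s)-2\,dx_2\wedge ds=d\xi\wedge d(y-s)+2\,dx_1\wedge ds.
\]
Hence, after a change of coordinates isotopic to the identity, $\omega_0$ has constant coefficients on each component of $\partial E_1$ and vanishes on the tori $\{y=\mathrm{const}\}$. Write these coordinates as $(\theta_1,\theta_2,y)$, where $\theta_1$ is longitudinal and $\theta_2$ is meridional.

Let $\sigma$ be a closed $2$--form on $E_1$ which is Poincar\'e dual to the product of $S^1_y$ with an arc from $\partial V_a$ to $\partial V_b$. We may take it to have constant coefficients on the boundary. For small $\epsilon\neq0$ the form $\omega=\omega_0+\epsilon\sigma$ is symplectic, and is nowhere zero on the tori $\{y=\mathrm{const}\}$ in $\partial E_1$.

On each boundary component consider
\[
\lambda=\pm dy+\delta\beta,\qquad \beta=\cos(2\pi y)\,d\theta_1\pm\sin(2\pi y)\,d\theta_2 .
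\]
Choose the sign in $\beta$ so that $\lambda\wedge d\lambda>0$. For small $\delta>0$, the other sign can then be chosen so that $\lambda\wedge\omega>0$. Thus the boundary is weakly convex.

A substitution $\theta\mapsto\theta+g(y)$, with $g\co S^1\to\R^2$, turns $\lambda$ into $\delta\beta$, and is isotopic to the identity. For $\ker\beta$, the $\theta_1$--circles at $y=\frac14,\frac34$ and the $\theta_2$--circles at $y=0$ are Legendrian with contact framing $0$. The $y$--circles are Legendrian with contact framing $-1$.
\end{proof}

We orient all the $E_k$ compatibly with $\omega$. Let $\widehat E_k$ be the result of attaching $2$--handles along $a'$ and $b'$ with framing $-1$. For $k=1$ these are Weinstein handles, so $\widehat E_1$ is symplectic with weakly convex boundary \cite[Chapter 6]{Ge}.

Extend the cores of the handles by the annuli
\[
a\times[0,\tfrac13-r]\times\{\tfrac34\}\qquad\text{and}\qquad b\times[\tfrac23+r,1]\times\{\tfrac14\}.
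\]
This gives two disjoint disks meeting $\Sigma\times\{0\}\times S^1_y$ exactly in their boundaries. Surger this hypersurface ambiently along very thin neighborhoods of the disks, and call the result $P$.

The surgeries have coefficient $\pm1$ relative to the fibers $\Sigma$. So $P$ is the mapping torus of a product of one Dehn twist along $a$ and one along $b$. In other words, $P$ is the exterior of a genus one fibered knot in $S^3$. Its fiber is a plumbing of two Hopf bands with cores $a$ and $b$.

Choose a thin bicollar $P\times[-\tau,\tau]$ which agrees with $\Sigma\times[-\tau,\tau]\times S^1_y$ away from the disks, and define
\[
C(k)=(P\times[-\tau,\tau])\cup(V_k\times S^1_y)\subset\widehat E_k.
\]
The boundary $S=\partial C(k)$ and the complement of $C(k)$ in $\widehat E_k$ do not depend on $k$. The manifolds $C(k)$ form a family as in Proposition \ref{proposition:linear}.

In $S$ we have two disjoint knots
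\[
\kappa=\partial(\alpha\times[\tau,1-\tau])\times\{0\},\qquad \mu=\{q_0\}\times\{\tau\}\times S^1_y .
\]
We frame $\kappa$ by the $y$--direction and $\mu$ by the product framing. The annulus $((\alpha\times[\tau,1-\tau])-\operatorname{int}V_b)\times\{0\}$ joins $\kappa$ to $\ell$. Increasing $s$ gives an annulus joining $\mu$ to $m$. These annuli are disjoint, lie outside $\operatorname{int}C(k)$, and respect the framings. Adding their neighborhoods to $C(k)$, we may regard tubular neighborhoods of $\kappa$ and $\mu$ in $S$ as tubular neighborhoods of $\ell$ and $m$ in $\partial\widehat E_k$.

Let $w\subset S$ be the positively clasped Whitehead double of $\kappa$, untwisted with respect to the framing of $\kappa$. We give $w$ its Seifert framing. It is null-homotopic in a tubular neighborhood of $\kappa$. In $\partial\widehat E_1$ it is represented by the Legendrian Whitehead double of $\ell$, which has contact framing $+1$.

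\begin{lemma}
\label{lemma:block}
\begin{enumerate}
\item There is a diffeomorphism $C(k)\cong P\times I$ taking $\mu$ to a $0$--framed meridian.
\item The knot $w$ bounds a disk in $C(0)$ over which its framing extends.
\item Attaching a $2$--handle to $C(k)$ along $\mu$ gives $B^4$, and $w$ becomes a $0$--framed unknot in $\partial B^4$.
\item Let $T_b$ be a parallel copy of $\partial V_b\times\{0\}$ in the interior of $\widehat E_0$. Then $T_b$ is homologous to an embedded sphere with trivial normal bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $\partial\Sigma$ is a longitude of $V_k$ for every $k$. So adding $V_k\times S^1_y$ to $P\times[-\tau,\tau]$ only adds a collar, which gives (1).

The annulus $\alpha\times S^1_s$ and two meridian disks of $V_0$ form a sphere in $N_0\times\{0\}$. The part of this sphere inside $C(0)$ is a disk bounded by $\kappa$, over which the framing extends. The Whitehead double of this disk proves (2).

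The same sphere misses $V_a$ and meets $V_b$ in one meridian disk, so it provides a compressing disk for $T_b$. Compressing inside the hypersurface $\{y=0\}$ proves (4).

For (3), slide $q_0$ to $\partial\Sigma$ in the complement of $a\cup b\cup\alpha$. This moves $\mu$ to $\partial P\times I$ without crossing $\kappa$. Attaching the handle then gives $B\times I$, where $B$ is the $3$--ball obtained from $P$ by attaching a $2$--handle along the meridian.

The pair consisting of the new boundary and $\kappa$ does not depend on $k$, so we identify it for $k=0$. Then $\kappa=\partial(\alpha\times I)$. Closing up $\alpha$ by an arc of $\partial\Sigma$ gives a curve isotopic to $a$, which is unknotted in $S^3$ as the core of a Hopf band. Thus $\alpha$ is a trivial arc in $B$ and $\kappa$ is unknotted. Its framing is zero because it extends over a disk in $B^4$. The same therefore holds for $w$.
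\end{proof}

\subsection{Towers}

We define $3$--manifolds $Y_n$ with framed knots $\mu_n$, starting from $(Y_0,\mu_0)=(S,\mu)$. For $n\geq1$ let
\[
W_n(k)=\big((Y_{n-1}\times I)\natural C(k)\big)\cup(\text{$2$--handle along }\mu_{n-1}\#w),
\]
where the boundary sum is taken at points of $\mu_{n-1}$ and $w$, and the handle has the sum of the two framings. Let $Y_n$ be the outgoing boundary, and let $\mu_n$ be the curve $\mu$ in the new copy of $S$. These do not depend on $k$. Let $h_n$ be the cobordism obtained by attaching a $2$--handle to $Y_n\times I$ along $\mu_n$.

Fix a base ball in $Y_0$ away from $\mu_0$. It persists in every $Y_n$, and we use product base arcs throughout.

\begin{lemma}
\label{lemma:tower}
\begin{enumerate}
\item $W_n(k)\cup h_n\cong h_{n-1}$ relative to $Y_{n-1}$. In particular, $h_n$ is a cobordism from $Y_n$ to $S^3$.
\item $W_n(0)$ is the composite of $h_{n-1}$ and a cobordism from $S^3$ to $Y_n$.
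\end{enumerate}
Both statements respect the base arcs.
\end{lemma}

\begin{proof}
For (1), attach the handle along $\mu_n$ first and apply Lemma \ref{lemma:block}(3).

For (2), take the band sum of the core of the $2$--handle of $W_n(0)$ with the disk from Lemma \ref{lemma:block}(2). The result is a disk bounded by $\mu_{n-1}$ over which the framing extends. A neighborhood of the union of $Y_{n-1}$ and this disk is $h_{n-1}$.

All of this takes place away from the base arcs.
\end{proof}

For a sequence of integers $\mathbf{k}=(k_1,k_2,\dots)$, put
\[
K_n=C(1)\cup W_1(k_1)\cup\dots\cup W_n(k_n),\qquad R(\mathbf{k})=\bigcup_nK_n.
\]
By Lemmas \ref{lemma:block}(3) and \ref{lemma:tower}(1), we have $K_n\cup h_n\cong B^4$. The same holds if $C(1)$ is replaced by $C(0)$.

\begin{proposition}
\label{proposition:homeo}
The manifold $R(\mathbf{k})$ is homeomorphic to $\R^4$.
\end{proposition}

\begin{proof}
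Since $K_n\cup h_n\cong B^4$, the manifold $K_n$ has the homology of a circle, generated by $\mu_n$. Since $h_n$ ends in $S^3$, the group $\pi_1(Y_n)$ is normally generated by $\mu_n$. The group $\pi_1(C(k))$ is normally generated by $\mu$. Since $w$ is null-homotopic, $\mu_n$ is null-homotopic in $W_{n+1}(k_{n+1})$.

It follows that $R(\mathbf{k})$ is acyclic. By van Kampen's theorem, it also follows that $R(\mathbf{k})$ and all the $R(\mathbf{k})-\operatorname{int}K_n$ are simply connected. So $R(\mathbf{k})$ is contractible and simply connected at infinity, and Freedman's theorem \cite[Corollary 1.2]{Fr} applies.
\end{proof}

Write $F_n(k)=F_{W_n(k)}$. Let $L_n\subset\cH(Y_n)$ be the kernel of $F_{h_n}\co\cH(Y_n)\to\cH(S^3)$. Since $F_{h_n}(e(K_n))$ is a generator, we have $e(K_n)\neq0$ and
\begin{equation}
\label{eq:split}
\cH(Y_n)=\Lambda\, e(K_n)\oplus L_n .
\end{equation}
By Lemma \ref{lemma:tower}(1), $F_n(k)$ maps $L_{n-1}$ to $L_n$.

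\begin{proposition}
\label{proposition:multiply}
On $L_{n-1}$ we have $F_n(k)=\pm k\,F_n(1)$.
\end{proposition}

\begin{proof}
The cobordism $(Y_{n-1}\times I)\natural C(k)$ is the sum along base arcs of $Y_{n-1}\times I$ and $C(k)-B^4$, under an identification of boundaries independent of $k$. By Proposition \ref{proposition:kunneth} it induces the map $z\mapsto z\otimes e(C(k))$, up to sign and fixed isomorphisms. The $2$--handle which follows does not depend on $k$.

Proposition \ref{proposition:linear} therefore gives linear maps $A$ and $B$ with $F_n(k)=\pm(A+kB)$ for all $k$. By Lemma \ref{lemma:tower}(2), $A=\pm F_n(0)$ vanishes on $L_{n-1}$.
\end{proof}

\begin{proposition}
\label{proposition:survive}
For every $n$ and $p$, the composite $F_n(1)\circ\dots\circ F_1(1)$ is nonzero on $L_0$.
\end{proposition}

\begin{proof}
For $i=0,1$ put $K^i=C(i)\cup W_1(1)\cup\dots\cup W_n(1)$. We first embed $K^1$ in a closed symplectic manifold.

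Take copies of $\widehat E_1$ numbered $0,\dots,n$. For $1\leq j\leq n$, use a Weinstein $1$--handle to form the Legendrian connected sum of $m$ in copy $j-1$ with the Legendrian Whitehead double of $\ell$ in copy $j$. The contact framing of this sum is $-1+1+1=1$. So a Weinstein $2$--handle along it has framing $0$, as in the definition of $W_j(1)$. After attaching these handles we have a symplectic manifold with weakly convex boundary which contains $K^1$.

Add two further components. One is $T^2\times D^2$ with a product symplectic form, whose boundary is weakly convex as in the proof of Lemma \ref{lemma:convex}. The other is a Stein domain with $b^+\geq2$. Connect all boundary components by Weinstein $1$--handles. By \cite{El,Et}, the result embeds in a closed connected symplectic manifold $Z^1$.

Join $K^1$ to $T^2\times D^2$ by an arc in $Z^1$. This gives a decomposition $Z^1=(K^1)^\sharp\cup O$ with $b^+(O)\geq2$. Lemma \ref{lemma:symplectic} provides a linear map $c\co\cH(Y_n)\to\Lambda$ with $c(e(K^1))\neq0$.

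The manifold $Z^0=(K^0)^\sharp\cup O$ is obtained from $Z^1$ by replacing $C(1)$ by $C(0)$ in copy $0$. We take this $C(i)$ without the added neighborhoods of the annuli, so that it is disjoint from the torus $T_b$ of that copy. By Lemma \ref{lemma:convex}, $T_b$ is nonzero in $H_2(Z^1;\R)$.

Since $H_2(C(i))=0$, the Mayer--Vietoris sequence shows that the kernel of
\[
H_2(Z^i-\operatorname{int}C(i);\R)\to H_2(Z^i;\R)
\]
is the image of $H_2(S;\R)$, for both values of $i$. Hence $T_b$ is also nonzero in $H_2(Z^0;\R)$. By Lemma \ref{lemma:block}(4), $Z^0$ contains a rationally essential sphere of square zero. Its Seiberg--Witten invariants therefore vanish \cite{FS}, and $c(e(K^0))=0$ by \eqref{eq:pairing}.

Neither $e(C(0))$ nor $e(C(1))$ lies in $L_0$, which has codimension one. So $z=e(C(1))-\zeta\, e(C(0))$ lies in $L_0$ for some $\zeta\in\Lambda$. The image of $z$ in $\cH(Y_n)$ is $\pm e(K^1)\pm\zeta\, e(K^0)$, on which $c$ is nonzero.
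\end{proof}

Fix a sequence $p_1,p_2,\dots$ in which every prime occurs infinitely often. For a set $Q$ of primes, define
\[
R_Q=R(\mathbf{k}),\qquad\text{where}\quad k_j=\begin{cases}1&\text{if }p_j\in Q,\\ p_j&\text{if }p_j\notin Q.\end{cases}
\]
For $n\leq n'$ let $F_{n,n'}\co\cH_p(Y_n)\to\cH_p(Y_{n'})$ be the map induced by the part of $R_Q$ between $Y_n$ and $Y_{n'}$. Its rank is nonincreasing in $n'$. Let $\rho_p(Q,n)$ be the limit of this rank, and let $\overline\rho_p(Q,n)$ be the same limit for the opposite orientation of $R_Q$.

\begin{theorem}
\label{theorem:ranks}
For all $n$:
\begin{enumerate}
\item if $p\notin Q$, then $\rho_p(Q,n)=\overline\rho_p(Q,n)=1$;
\item if $p\in Q$, then $\rho_p(Q,n)\geq2$ and $\overline\rho_p(Q,n)\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $F_{n,n'}$ respects the splittings \eqref{eq:split}. By Proposition \ref{proposition:multiply}, its rank is one more than the rank of
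\[
k_{n+1}\cdots k_{n'}\;F_{n'}(1)\circ\dots\circ F_{n+1}(1)\co L_n\to L_{n'} .
\]
The proofs of \eqref{eq:split} and Proposition \ref{proposition:multiply} work for either orientation. This gives the bound $\overline\rho_p(Q,n)\geq1$. It also gives (1), because in that case $p$ divides infinitely many $k_j$.

If $p\in Q$, then $p$ divides no $k_j$. The displayed map is then nonzero by Proposition \ref{proposition:survive}.
\end{proof}

\section{End sums and the proof of the main theorem}
\label{section:ends}

We first turn the ranks above into an invariant of an end. Consider an end of a smooth oriented $4$--manifold which has a neighborhood homeomorphic to $M\times[0,\infty)$, with $M$ closed and connected. Fix a smooth proper ray converging to this end.

A \emph{cross-section} is a closed connected smooth hypersurface $Y$ which meets the ray transversely in one point, and which bounds a closed neighborhood of the end having no other ends. We only consider ends which have cross-sections going to infinity.

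If a cross-section $Y'$ lies beyond $Y$, the region between them is a cobordism with a base arc. Define
\[
r_p(Y)=\min_{Y'}\ \operatorname{rank}\big(\cH_p(Y)\to\cH_p(Y')\big).
\]
By the composition law, the minimum may be taken over any sequence of cross-sections going to infinity. The composition law also gives $r_p(Y)\leq r_p(Y')$ whenever $Y'$ lies beyond $Y$.

Any two rays converging to the end are properly homotopic. In dimension four, properly homotopic rays are ambiently isotopic, and the same holds for locally finite families of disjoint rays \cite[Section 4]{CG}. So the collection of functions $p\mapsto r_p(Y)$ does not depend on the ray.

For a nonorientable end, we apply these definitions to the orientation double cover of a neighborhood of the end. We write $\widetilde M$ for $M$ if it is orientable, and for its orientation double cover otherwise.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
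Fix a bijection between the finite binary strings and the primes. For $A\in2^\N$, let $Q(A)$ be the set of primes corresponding to the initial segments of $A$. These sets are infinite, and any two of them have finite intersection.

Fix a sequence $i(1),i(2),\dots$ in which every natural number occurs infinitely often. Given $x\in(2^\N)^\N$, put
\[
Q_j=Q(x_{i(j)}),\qquad R^j=R_{Q_j},
\]
and write $K^j_n$ for the compact pieces of $R^j$. The base arcs form a ray in $R^j$, which we extend slightly into the interior of $K^j_0$.

Choose one end of $X$, with smooth collar $M\times[0,\infty)$. Choose distinct points $z_0,z_1,\dots$ in an oriented ball in $M$, none of which is an accumulation point of the others. Let $X_x$ be obtained from $X$ by end summing with $R^j$ along the ray $\{z_j\}\times[j-\frac12,\infty)$, for all $j\geq1$. We use $\{z_0\}\times[0,\infty)$ as the base ray.

By Proposition \ref{proposition:homeo}, $X_x$ is homeomorphic to $X$; see \cite[Appendix]{Go85} and \cite{CG}. It is exhausted by boundary sums of a compact core of $X$ with $K^1_n,\dots,K^n_n$. Each $K^j_n$ embeds in $B^4$, so $X_x$ is small when $X=\R^4$.

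The $n$th piece of this exhaustion, and its inclusion in the next, depend on only finitely many binary digits of $x$. Hence $x\mapsto X_x$ is Borel for the usual codings of smooth manifolds by countable atlases or triangulations \cite{BS}.

Suppose that $x=^+y$. Every summand occurs infinitely often, so a permutation $\pi$ of the indices matches the summands of $X_x$ with those of $X_y$. Move the $j$th ray to the $\pi(j)$th ray inside the product of the chosen ball with $[\min(j,\pi(j))-\frac12,\infty)$. This is a proper homotopy of the whole family of rays, and it respects the local orientations. It can therefore be replaced by an ambient isotopy, and $X_x$ is diffeomorphic to $X_y$.

For the converse we compute the ranks of the modified end. Put $d_p=\dim\cH_p(\widetilde M)$. By Lemma \ref{lemma:nonzero} this is positive and independent of the orientation.

Assume first that $M$ is orientable. The exhaustion gives cross-sections
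\[
S_n=M\#Y_n\#\cdots\#Y_n,
\]
with $n$ copies of $Y_n$. The cobordism from $S_n$ to $S_{n'}$ is a sum along base arcs of
\begin{itemize}
\item the product $M\times I$;
\item the cobordisms $K^j_{n'}-\operatorname{int}K^j_n$, for $j\leq n$;
\item the cobordisms $K^j_{n'}-B^4$ starting at $S^3$, for $n<j\leq n'$.
\end{itemize}
Those of the last kind induce maps of rank one, because $e(K^j_{n'})\neq0$ for either orientation. So Proposition \ref{proposition:kunneth} gives
\[
r_p(S_n)=d_p\prod_{j\leq n}\rho_p(Q_j,n).
\]
For the opposite orientation the same formula holds with $\overline\rho_p$ in place of $\rho_p$.

If $M$ is nonorientable, each $R^j$ lifts to the double cover once with each orientation. Writing $S_n$ for the lifted cross-section, we get
\[
r_p(S_n)=d_p\prod_{j\leq n}\rho_p(Q_j,n)\,\overline\rho_p(Q_j,n).
\]

In both cases let $r_p^*(Y)$ be the larger of the two values of $r_p(Y)$ given by the two orientations. Theorem \ref{theorem:ranks} shows that
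\begin{equation}
\label{eq:primes}
\{p\,|\,r^*_p(S_n)>d_p\}=Q_1\cup\dots\cup Q_n .
\end{equation}

It also shows that $r_p^*(S_n)\to\infty$ for $p\in Q_1$, since $R^1$ occurs infinitely often. On any other end of $X_x$, which is a smooth product, $r^*_p$ is bounded for each $p$. So a diffeomorphism $X_x\to X_y$ takes the modified end to the modified end.

Let $\mathcal{I}(x)$ be the collection of all sets of primes which are contained in $\{p\,|\,r_p^*(Y)>d_p\}$ for some cross-section $Y$ of the modified end of $X_x$. We have just seen that $\mathcal{I}(x)=\mathcal{I}(y)$ whenever $X_x$ and $X_y$ are diffeomorphic.

By monotonicity of $r_p$ and \eqref{eq:primes}, $\mathcal{I}(x)$ consists of the subsets of finite unions of the sets $Q(x_i)$. The set $Q(A)$ is infinite, and meets $Q(x_i)$ in a finite set unless $A=x_i$. Therefore
\[
\{x_i\,|\,i\in\N\}=\{A\in2^\N\,|\,Q(A)\in\mathcal{I}(x)\}.
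\]
Thus the diffeomorphism type of $X_x$ determines the set $\{x_i\,|\,i\in\N\}$.
\end{proof}

\end{document}
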